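\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{\textbf{\large On the Number of Equations Defining\\ a Connected Projective Algebraic Set}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that a closed subset of $\PP^n_k$ is the zero set of $n-1$ forms if and only if it is connected and has positive dimension. For homogeneous ideals, the second vanishing theorem for local cohomology is therefore always accounted for by equations.
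\end{abstract}

\noindent\textbf{\emph{Keywords}:} \emph{Local cohomology, Matlis duality, arithmetic rank, Frobenius.}\\
\emph{2020 Mathematics Subject Classification. 13D45, 14M10, 13A35.}

\section{Introduction}

Let $k$ be an algebraically closed field, $R=k[x_0,\dots,x_n]$ with $n\geq2$, and $\fm=(x_0,\dots,x_n)$. Let $I\subseteq\fm$ be a homogeneous ideal with zero set $X\subseteq\PP^n$. We write $\cd(I)$ for the largest $i$ with $\HH^i_I(R)\neq0$, and $\ara(X)$ for the least number of forms whose common zero set is $X$. The \v{C}ech complex gives $\cd(I)\leq\ara(X)$. A basic problem is to decide when the vanishing of local cohomology is accounted for by equations.

This problem led to the study of the Matlis duals $D(\HH^i_I(R_\fm))$. Suppose that $\HH^i_I(R)=0$ for $i\neq c$ and that $f_1,\dots,f_c\in I$ is a regular sequence of forms. By a theorem of Hellus \cite[Corollary 1.1.4]{Hel}, the $f_j$ generate $IR_\fm$ up to radical exactly when they form a regular sequence on $D(\HH^c_I(R_\fm))$. The supports of these duals were determined by Lyubeznik and Y\i ld\i r\i m \cite{LY} in characteristic $p$ and by Mahmut\c{c}epo\u{g}lu \cite{Mah} in characteristic zero. These results do not supply the regular sequence. As Hartshorne and Polini \cite{HP} point out, finding one amounts to finding the equations.

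There are two vanishing theorems whose hypotheses involve only the Zariski topology of $X$ (see \cite{Ha68}):
\begin{itemize}
\item $\cd(I)\leq n$ if and only if $X$ is nonempty;
\item $\cd(I)\leq n-1$ if and only if $X$ is connected and has positive dimension.
\end{itemize}
The first is accounted for by the theorem of Storch \cite{St} and Eisenbud--Evans \cite{EE} that every nonempty $X$ is the zero set of $n$ forms. Whether the second is accounted for in the same way is a classical question; see \cite{Ly89} for a survey. Already for curves in $\PP^3$ it is posed as an open problem in \cite{HP}. In characteristic $p$, affirmative answers for special curves are due to Hartshorne \cite{Ha79}, to Ferrand \cite{Fer} (curves with a cuspidal plane projection) and to Moh \cite{Moh} (monomial curves). The corresponding problem in affine space was solved in characteristic $p$ by Cowsik and Nori \cite{CN} for curves and by Lyubeznik \cite{Ly92} in higher dimension.

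We answer the projective question in characteristic $p$, in all dimensions.

\begin{theorem}\label{main}
Assume that $k$ has characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is the zero set of $n-1$ forms;
\item[(ii)] $\HH^n_I(R)=\HH^{n+1}_I(R)=0$;
\item[(iii)] $X$ is connected and has positive dimension.
\end{enumerate}
\end{theorem}

Nothing is assumed about the singularities of $X$ or the dimensions of its components. For instance, every surface in $\PP^4$ is the intersection of three hypersurfaces. The theorem also gives exact values of $\ara(X)$, and it supplies the sequences in Hellus's criterion when $\dim R/I=2$.

\begin{corollary}\label{cor}
Assume that $k$ has characteristic $p>0$.
\begin{enumerate}
\item[(a)] If $\cd(I)\geq n-1$, then $\ara(X)=\cd(I)$.
\item[(b)] If $X$ is connected and Frobenius is not nilpotent on $\HH^1(X,\OO_X)$, then $\ara(X)=n-1$. This applies to every embedding of a nonzero ordinary abelian variety.
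\item[(c)] If $\HH^i_I(R)=0$ for all $i\neq n-1$, then $I$ contains a regular sequence of length $n-1$ on $D(\HH^{n-1}_I(R_\fm))$.
\end{enumerate}
\end{corollary}

The threshold in (a) cannot be lowered. If $E$ is a supersingular plane cubic, the Segre product $E\times\PP^1\subseteq\PP^5$ has $\cd=3$ and $\ara=4$ \cite{SW}. Our proof does not cover characteristic zero or non-homogeneous ideals.

The main tool is a group of homeomorphisms of $\PP^n$, generated by the linear maps and the substitutions $x_i\mapsto x_i+F^{1/q}$. Here $q$ is a power of $p$ and $F$ is a form of degree $q$ in the other variables. Suitable $n-2$ forms define $X$ locally away from a curve in $X$. For $n\geq4$ we move this curve into a hyperplane and use induction on $n$. For $n=3$ we move a given connected curve so that a plane projection of one component has a point of very high multiplicity. This leaves room to construct a surface on which the whole curve is cut out by one equation.

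The use of Frobenius to descend functions along injective maps comes from \cite{CN,Fer,Ha79}. The surface we construct is an inseparable version of Cayley's monoids.

\section{Preliminaries}

From now on $k$ has characteristic $p>0$. Varieties are reduced but may be reducible, and points are closed points. A \emph{curve} has pure dimension one. The affine cone over $C\subseteq\PP^n$ is denoted by $\widehat C$.

Call a function $f:Y\to k$ on an affine variety \emph{perfect} if $f^q$ is regular for some power $q$ of $p$. The perfect functions form a ring. The next lemma is well known (compare \cite[Section 6]{Kol}).

\begin{lemma}\label{descent}
Let $\rho:Y'\to Y$ be a finite surjective morphism of affine varieties and $f:Y\to k$ a function. If $f\circ\rho$ is perfect, then so is $f$. In particular, a function that is perfect on each member of a finite closed cover is perfect.
\end{lemma}

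\begin{proof}
Let $A\subseteq B$ be the coordinate rings. We may assume that $b=f\circ\rho$ lies in $B$. Put $A_e=A[b^{p^e}]$. We must show that $A_e=A$ for large $e$.

The supports of the finite $A$-modules $A_e/A$ decrease, so they are eventually constant. Suppose that the eventual support has a minimal prime $\mathfrak p$. Then $(A_e/A)_{\mathfrak p}$ has finite length for large $e$. Hence $A'=(A_e)_{\mathfrak p}$ is independent of $e$ for all $e\geq e_0$, say.

Let $c=b^{p^{e_0}}$. Since $c$ is constant on the fibers of $\rho$, the element $c\otimes1-1\otimes c$ of $A_{e_0}\otimes_AA_{e_0}$ lies in every maximal ideal, so it is nilpotent. Thus $c^q\otimes1=1\otimes c^q$ for a large power $q$ of $p$. As $A'=A_{\mathfrak p}[c^q]$, we get $a\otimes1=1\otimes a$ for all $a\in A'$. The finite module $M=A'/A_{\mathfrak p}$ then satisfies $M\otimes M=0$. So $M=0$, a contradiction.

For the last assertion, take $Y'$ to be the disjoint union of the members of the cover.
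\end{proof}

By a \emph{cone} we mean an affine variety whose coordinate ring is $\mathbb N$-graded, with $k$ in degree zero. A function $f$ on a cone has \emph{degree one} if $f(\lambda y)=\lambda f(y)$ for all $\lambda\in k$. A perfect function of degree one on a closed subcone extends to one on the whole cone: lift a homogeneous $q$-th power and take its $q$-th root.

\begin{lemma}\label{image}
Let $f_1,\dots,f_m$ be perfect functions of degree one on a cone $Y$, with no common zero other than the vertex. Put $\psi=(f_1,\dots,f_m):Y\to k^m$. Then $\psi(Y)$ is a closed cone of dimension $\dim Y$, and it is irreducible if $Y$ is. Every perfect function of degree one on $Y$ that is constant on the fibers of $\psi$ equals $h\circ\psi$ for some perfect function $h$ of degree one on $k^m$.
\end{lemma}

\begin{proof}
For a large power $q$ of $p$, the map $(f_1^q,\dots,f_m^q)$ is a finite morphism. The coordinatewise $q$-th power map is a homeomorphism of $k^m$ that preserves perfect functions. Now apply Lemma \ref{descent}, and extend from $\psi(Y)$ to $k^m$.
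\end{proof}

A \emph{shear} is a map $k^{n+1}\to k^{n+1}$ that adds to one coordinate a perfect function of degree one of the other coordinates. It commutes with scalars, and its inverse is a shear. The pullback of a form under a shear has a power that is a form. Hence a shear induces a homeomorphism of $\PP^n$ that preserves $\ara$. A \emph{coordinate system} will mean the tuple of components of a composite of shears and linear automorphisms. In proving Theorem \ref{main} we may pass to any coordinate system.

\begin{lemma}\label{connect}
Let $X\subseteq\PP^n$ be connected of positive dimension, and let $K\subseteq X$ be closed of dimension at most one. There is a connected curve $C$ with $K\subseteq C\subseteq X$ that meets every irreducible component of $X$ and contains those of dimension one. For any such $C$ and any hyperplane $G\supseteq C$, the set $X\cap G$ is connected.
\end{lemma}

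\begin{proof}
Any two points of an irreducible variety lie on an irreducible curve in it \cite[Section 6]{Mum}. Take a finite subset of $X$, with at least two points, that meets every component of $K$ and of $X$. Join its points by chains of curves in $X$, and add $K$ and the one-dimensional components of $X$. This gives $C$.

If $X_i$ is a component of dimension at least two, then $X_i\cap G$ is connected, by \cite[III, Corollary 7.9]{Ha77} applied to the normalization of $X_i$. It also meets $C$. So $X\cap G$ is connected.
\end{proof}

\section{Proofs}

We start with the inductive step, which is valid in every characteristic.

\begin{lemma}\label{step}
Let $X\subseteq\PP^n$ be closed, and let $G=V(x_n)$ meet $X$. Assume that
\begin{enumerate}
\item[(a)] $X\cap G$ is the zero set in $G$ of $r$ forms;
\item[(b)] there are forms $h_1,\dots,h_r$ vanishing on $X$ such that $V(h_1,\dots,h_r)$ coincides with $X$ on an open neighborhood $W$ of $X\setminus G$.
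\end{enumerate}
Then $X$ is the zero set of $r+1$ forms.
\end{lemma}

\begin{proof}
Let $I_X$ be the radical ideal of $X$, and write $X\cap G=V(x_n,g_1,\dots,g_r)$. A power of each $g_i$ lies in $I_X+(x_n)$, so we may assume that $g_i\in I_X$. Put $J=(h_1,\dots,h_r)$. After raising the $g_i$ to a high power, we may also assume that $\deg g_i>\deg h_i$ and that $g_i\in J^2$ at every point of $W$. Define
\[
f_i=g_i+x_n^{\deg g_i-\deg h_i}\,h_i\in I_X\qquad(1\leq i\leq r),
\]
and let $S$ be the closure of $V(f_1,\dots,f_r)\setminus X$.

In the local ring at a point of $X\setminus G$ we have $(f_1,\dots,f_r)+J^2=J$. By Nakayama's lemma, $(f_1,\dots,f_r)=J$ there, so the point is not in $S$. Thus $S\cap X\subseteq G$. Since $f_i\equiv g_i\pmod{x_n}$, we also have $S\cap G\subseteq X$.

By the first inclusion, $x_n^m=u+v$ for some $m\geq1$ and some forms $u\in I_X$ and $v\in I_S$. On $S$ we have $u=x_n^m$. By the second inclusion,
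\[
V(f_1,\dots,f_r,u)=X\cup(S\cap G)=X.\qedhere
\]
\end{proof}

The next three lemmas provide the base of the induction. We use coordinates $x,y,z,w$ on $\PP^3$. We write $\pi=(x:y:z)$ for the projection from $o=(0:0:0:1)$, and a bar denotes the image under $\pi$.

\begin{lemma}\label{coords}
Let $C\subseteq\PP^3$ be a curve and $C_1$ an irreducible component of $C$. In a suitable coordinate system, $o\notin C$ and the following hold.
\begin{enumerate}
\item[(a)] There is a finite set $N\subseteq\overline C$ such that $C$ has exactly one point over each point of $\overline C\setminus N$ and exactly two points $P'_\nu,P''_\nu$ over each $\nu\in N$. The curve $C$ has only one branch at each of $P'_\nu$ and $P''_\nu$.
\item[(b)] The plane curve $\overline C_1$ has a point outside $N$ of multiplicity at least $\frac34\deg\overline C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep $C$ and $\OO_C(1)$ fixed and vary the coordinate functions. Call a fiber \emph{multiple} if it has more than one point.

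The triples consisting of two distinct points of $C$ and a point on the line through them form a family of dimension three. So the projection of $C$ from a general point has finitely many multiple fibers. Choose linear coordinates $(a,b,c,e)$ such that this projection is $(a:b:c)$ and $a,b$ have no common zero on $C$. Fix a smooth point $P$ of $C$ with $P\in C_1$ and $a(P)\neq0$, and put $\gamma=\deg C_1$. For a perfect function $f$ of degree one on $\widehat C$, put $\ord_Pf=\ord_P(f^q)/q$, with $q$ a large power of $p$.

\medskip\noindent
\emph{Claim. Let $(a,b,c,e)$ be any coordinate system such that $a(P)\neq0$, the functions $a,b$ have no common zero on $C$, and $(a:b:c)$ has finitely many multiple fibers on $C$. Then a shear replaces $e$ by a function $e'$ with the following properties: $\ord_Pe'\geq\frac34\gamma$; the functions $a,e'$ have no common zero on $C$; and $(a:b:e')$ has finitely many multiple fibers on $C$, each consisting of two smooth points other than $P$.}

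\medskip
For a large power $q$ of $p$, the map $\tau=(a^q:b^q):C\to\PP^1$ is a finite morphism, whose fibers do not depend on $q$. Let $\Delta$ be a finite union of fibers of $\tau$ that contains $P$, the singular points of $C$, the zeros of $a$, and the multiple fibers of $(a:b:c)$.

We first adjust $e$ linearly. Adding a general multiple of $c$ makes $(a:b:e)$ injective on $\Delta$. Adding a general multiple of $b$ then makes $e$ nonzero at the zeros of $a$. Finally, adding a multiple of $a$ gives $e(P)=0$. No step undoes an earlier one.

Put $m=\lceil3q\gamma/4\rceil$. Let $\Lambda$ be the affine space of sections $\sigma\in\HH^0(C,\OO_C(q))$ that take the same values as $e^q$ on $\Delta$ and satisfy $\ord_P\sigma\geq m$. Let $\mathcal I$ be the ideal sheaf of $\Delta\setminus\{P\}$. If $q$ is large, then
\[
\HH^1\bigl(C,\ \mathcal I\otimes\OO_C(q)(-mP-P_1-P_2-P_3)\bigr)=0
\]
for all $P_1,P_2,P_3\in C\setminus\Delta$. Indeed, $\mathcal I$ contains, with finite colength, the direct image of a fixed line bundle on the normalization of $C$, and the degree of the twist tends to infinity with $q$ on every component. So $\Lambda$ is nonempty, and the values of $\sigma\in\Lambda$ at any three distinct points outside $\Delta$ can be prescribed freely.

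The pairs, and also the triples, of distinct points of $C\setminus\Delta$ in a common fiber of $\tau$ form families of dimension at most one. Requiring $\sigma/a^q$ to be constant on a given pair is a condition of codimension one in $\Lambda$. On a given triple it has codimension two. Hence, for general $\sigma\in\Lambda$, the function $\sigma/a^q$ is constant on only finitely many such pairs and on no such triple.

Put $e'=\sigma^{1/q}$ on $\widehat C$. Since $\Delta$ is a union of fibers of $\tau$ and $e'=e$ on $\Delta$, the multiple fibers of $(a:b:e')$ avoid $\Delta$. So $e'$ has the three required properties. Moreover, $e'-e$ vanishes over $\Delta$, so it is constant on the fibers of $(a,b,c):\widehat C\to k^3$. By Lemma \ref{image}, $e'=e+h(a,b,c)$ on $\widehat C$, with $h$ perfect of degree one. This proves the claim.

\medskip
Apply the claim to $(a,b,c,e)$. Then apply it to $(a,e',b,c)$, replacing $c$ by $c'$. Set $(x,y,z,w)=(a,e',c',b)$.

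A finite, generically injective morphism of irreducible projective curves induces a purely inseparable map of their normalizations. Such a map is bijective, and it multiplies degrees and orders of vanishing by the same factor. Apply this to the morphisms given by $q$-th powers of the new coordinates. We find that smooth points of the original curve have one branch in the new coordinates, which gives (a). We also find that $y$ and $z$ vanish to order at least $\frac34\deg\overline C_1$ on the branch of $\overline C_1$ at $\pi(P)=(1:0:0)$, which gives (b).
\end{proof}

In this situation $\overline C$ has exactly two branches at each $\nu\in N$. We call them the first and second branch, according as they come from $P'_\nu$ or $P''_\nu$. For each $\nu$, fix a linear form $l_\nu$ in $x,y,z$ with $l_\nu(\nu)\neq0$. Dividing by powers of $l_\nu$, we regard forms as elements of the completed local ring $\widehat\OO_\nu$ of $\PP^2$.

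\begin{lemma}\label{ample}
Let $C$ be a connected curve satisfying the conclusions of Lemma \ref{coords}. There are a form $\phi\in k[x,y,z]$ with $V(\phi)=\overline C$, a power $q$ of $p$, and factorizations
\[
\phi=U_\nu^{\alpha_\nu}V_\nu^{\beta_\nu}\ \text{ in }\widehat\OO_\nu,\qquad \alpha_\nu,\beta_\nu\geq1,\qquad\alpha_\nu+\beta_\nu=q\qquad(\nu\in N),
\]
with the following properties. The zero sets of $U_\nu$ and $V_\nu$ are the first and second branch at $\nu$. If $\fa$ is the ideal sheaf that is trivial outside $N$ and has completed stalks $(U_\nu,V_\nu)^q$, and $T\to\PP^2$ is its blow-up, then $\LL=\fa\OO_T\otimes\OO_{\PP^2}(\deg\phi)$ is ample.
\end{lemma}

\begin{proof}
Since $C$ is connected, we can number its components $C_1,\dots,C_r$ so that each $C_i$ with $i>1$ meets an earlier one. The curves $\overline C_i$ are distinct. Let $F_i$ be the equation of $\overline C_i$, and put $d_i=\deg F_i$.

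Let $\iota_\nu$ be the intersection number of the two branches at $\nu$. Let $\delta_{ij}$ be the sum of $\iota_\nu$ over those $\nu$ with one branch on $\overline C_i$ and the other on $\overline C_j$. For $i\neq j$, B\'ezout's theorem gives $\delta_{ij}\leq d_id_j$. This inequality is strict if $C_i$ meets $C_j$, because a common point does not lie over $N$. If $\mu$ is the multiplicity in Lemma \ref{coords}(b), the genus formula gives
\[
2\delta_{11}\leq(d_1-1)(d_1-2)-\mu(\mu-1)\leq d_1^2-\mu^2<\tfrac12d_1^2 .
\]
So we can fix $\varepsilon>0$ with $4\delta_{11}+\varepsilon\sum_{j>1}\delta_{1j}<d_1^2$.

Let $\phi=\prod F_i^{m_i}$, with $m_i\geq1$ to be chosen, and put $d=\deg\phi$. In $\widehat\OO_\nu$, factor $\phi=\phi'_\nu\phi''_\nu$ according to the two branches. For $t=(t_\nu)\in(0,1)^N$ and an irreducible plane curve $\Gamma$, define
\[
\ell_t(\Gamma)=\sum_{\nu\in N}\sum_{\xi}\min\left\{\frac{\ord_\xi\phi'_\nu}{t_\nu},\ \frac{\ord_\xi\phi''_\nu}{1-t_\nu}\right\},
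\]
where $\xi$ runs over the branches of $\Gamma$ at $\nu$. We shall choose the $m_i$ and $t$, with all $t_\nu\in\mathbb Z[1/p]$, so that
\begin{equation}\label{pos}
\ell_t(\Gamma)<d\deg\Gamma
\end{equation}
for every $\Gamma$.

Replacing $\phi$ by a power does not affect (\ref{pos}). If $t_\nu=\alpha_\nu/q$ and $\beta_\nu=q-\alpha_\nu$, then after such a replacement we can write $\phi'_\nu=U_\nu^{\alpha_\nu}$ and $\phi''_\nu=V_\nu^{\beta_\nu}$. For the resulting ideal $\fa$ we have
\begin{equation}\label{ell}
\ell_t(\Gamma)=\sum_\nu\sum_\xi\ord_\xi\fa .
\end{equation}

\emph{The components of $\overline C$.} Put $\lambda_1=\varepsilon$ and $\lambda_j=1$ for $j>1$. If the first branch at $\nu$ lies on $\overline C_i$ and the second on $\overline C_j$, set $t_\nu=\lambda_im_i/(\lambda_im_i+\lambda_jm_j)$. The first branch then contributes $(m_j+m_i\lambda_i/\lambda_j)\iota_\nu$ to $\ell_t(\overline C_i)$, and symmetrically for the second. Hence
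\[
dd_i-\ell_t(\overline C_i)=m_i\Bigl(d_i^2-4\delta_{ii}-\sum_{j\neq i}\frac{\lambda_i}{\lambda_j}\delta_{ij}\Bigr)+\sum_{j\neq i}m_j(d_id_j-\delta_{ij}).
\]
This is positive for $i=1$. For $i>1$, the last sum is at least $m_j$ for some $j<i$. So if $m_i=M^{r-i}$ with $M$ large, then (\ref{pos}) holds for all $\overline C_i$. This is an open condition on $t$. We may therefore move $t$ into $\mathbb Z[1/p]^N$ and form $\fa$ as above.

\emph{The other curves.} Writing $(U_\nu\cdot V_\nu)$ for the local intersection number, we have
\[
e:=\sum_\nu q^2(U_\nu\cdot V_\nu)=\sum_im_i\,\ell_t(\overline C_i)<d^2 .
\]
The colength of $\fa^j$ is $ej^2/2+O(j)$. So for some large $j$ there is a nonzero form $\Theta$ of degree $jd-1$ that lies in $\fa^j$ at every $\nu$. By (\ref{ell}) and B\'ezout's theorem,
\[
\ell_t(\Gamma)\leq(d-1/j)\deg\Gamma\qquad\text{whenever }\Gamma\not\subseteq V(\Theta).
\]
Given $\theta>1$, we have $\ell_{t'}\leq\theta\,\ell_t$ for all $t'$ close enough to $t$. Hence, for all $t'$ near $t$, inequality (\ref{pos}) holds except possibly for the components of $V(\Theta)$ not contained in $\overline C$.

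These components have finitely many branches at points of $N$. For such a branch $\xi$ at $\nu$, put $A=\ord_\xi\phi'_\nu$ and $B=\ord_\xi\phi''_\nu$. Then
\[
\min\{A/t'_\nu,\ B/(1-t'_\nu)\}\leq A+B=\ord_\xi\phi,
\]
with equality only if $t'_\nu=A/(A+B)$. Choose $t'\in\mathbb Z[1/p]^N$ near $t$ and avoiding these finitely many values. By B\'ezout's theorem, (\ref{pos}) then holds for every $\Gamma$. Replace $t$ by $t'$, and redefine $q$, $\phi$ and $\fa$ accordingly.

\emph{Ampleness.} The fiber $E_\nu$ of $T$ over $\nu$ is a projective line with homogeneous coordinates $U_\nu,V_\nu$, and $\LL$ has degree $q$ on it. By (\ref{pos}) and (\ref{ell}), $\LL$ has positive degree on every other irreducible curve in $T$. The form $\phi$ defines a nonzero section of $\LL$ with nonempty zero set, so $\LL^2>0$ as well. By the Nakai--Moishezon criterion, which holds for singular projective surfaces \cite{Kle}, $\LL$ is ample.
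\end{proof}

\begin{lemma}\label{space}
Every connected curve $C\subseteq\PP^3$ is the zero set of two forms.
\end{lemma}

\begin{proof}
We use the coordinates of Lemma \ref{coords} and the notation of Lemma \ref{ample}, with $d=\deg\phi$. When $\nu\in N$ is fixed we omit the index $\nu$. Let $w'\neq w''$ be the values of $w/l$ at $P'$ and $P''$.

The section $\phi$ of $\LL$ restricts to $U^\alpha V^\beta$ on $E_\nu$. So its zero set is the strict transform $\widetilde C$ of $\overline C$. The first branch meets $E_\nu$ at $U=0$ and the second at $V=0$.

Let $Q$ be a large power of $p$. By Serre vanishing, there is a section $s$ of $\LL^Q\otimes\OO_{\PP^2}(-1)$ with
\[
s|_{E_\nu}=\frac{(U-V)^{qQ}}{w''-w'}\qquad\text{for every }\nu\in N,
\]
and which is nonzero at a chosen point of each component of $\widetilde C$ outside the $E_\nu$. Restricting to $\PP^2\setminus N$, we may also regard $s$ as a form of degree $Qd-1$, prime to $\phi$.

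\medskip\noindent
\emph{Step 1: an auxiliary cone.} Let $Y\subseteq k^4$, with coordinates $x,y,z,v$, be the irreducible cone
\[
sv=\phi^Q .
\]
Let $S$ be its normalization, and let $L\subseteq S$ be the locus $x=y=z=0$. Every point of $S\setminus L$ lies over a point of $\PP^2$.

To describe the points over $N$, read $sv=\phi^Q$ as an equation between sections of $\LL^Q$. It defines a hypersurface $Y'$ in the irreducible fourfold
\[
T\times_{\PP^2}\bigl((k^3\setminus0)\times k\bigr).
\]
The sections $s$ and $\phi$ have finitely many common zeros on $T$. So the locus $s=0$ in $Y'$ has dimension at most two, and $Y'$ is irreducible. Over $\nu$, the equation of $Y'$ says that $U\neq V$ and
\begin{equation}\label{v}
v=(w''-w')\,l\,\zeta^{\alpha Q}(\zeta-1)^{\beta Q},\qquad\text{where }\zeta=\frac{U}{U-V}.
\end{equation}
Thus $Y'\to Y\setminus\{x=y=z=0\}$ is proper, birational and quasi-finite. It follows that $S\setminus L$ is the normalization of $Y'$. In particular, $\zeta$ is a regular function on the part of $S\setminus L$ over $\nu$. It is invariant under scalars and takes every value in $k$.

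\medskip\noindent
\emph{Step 2: a fourth coordinate on $S$.} On the closed subcone $Z=\{\phi=0\}$ of $S$, define a function of degree one by
\[
\omega=\begin{cases}
v&\text{on }L,\\
v+w&\text{over }\overline C\setminus N,\\
l\,\bigl(w'+(w''-w')\zeta^{qQ}\bigr)&\text{over }\nu\in N.
\end{cases}
\]
In the second line, $w$ is the unique scalar with $(x,y,z,w)\in\widehat C$. We claim that $\omega$ is perfect.

For $\xi\in\overline C$, let $Z_\xi$ be the closure in $S$ of the part of $S\setminus L$ over $\xi$. Put $Z_0=\{v=0\}$. Then $Z$ is the union of $L$, $Z_0$, and the finitely many $Z_\xi$ with $\xi\in N$ or $s(\xi)=0$. By Lemma \ref{descent}, it suffices to treat these sets one at a time.

On $L$, and on $Z_\xi$ for $\xi\notin N$, the function $\omega$ is the sum of $v$ and a linear form in $x,y,z$.

Next let $\nu\in N$. Put $c=(w''-w')l$, and put $\eta=c\,\zeta^{qQ}$ on $Z_\nu\setminus L$. Since $qQ$ is a power of $p$, we have $\eta-c=c(\zeta-1)^{qQ}$. So (\ref{v}) gives
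\[
\eta^\alpha(\eta-c)^\beta=v^q .
\]
This equation is monic in $\eta$. Hence the closure of the graph of $\eta$ in $Z_\nu\times k$ is finite and surjective over $Z_\nu$. Over $L$ we have $c=0$, so $\eta^q=v^q$ and $\eta=v$. Therefore $\omega$ pulls back to the regular function $w'l+\eta$ on the whole closure. By Lemma \ref{descent}, $\omega$ is perfect on $Z_\nu$.

It remains to treat $Z_0$, which has pure dimension two. The part $Z_0^*$ over $\overline C\setminus N$ is dense, since its complement has dimension at most one. The graph of $\omega$ on $Z_0^*$ lies in $Z_0\times_{k^3}\widehat C$, so its closure $\Gamma$ is finite and surjective over $Z_0$. We check that $\omega$ pulls back to the coordinate $w$ on all of $\Gamma$. This is clear over $Z_0^*$ and over the vertex. Away from the vertex, $\Gamma$ maps to $\widetilde C\times C$, and by continuity it lands in the image of the normalization of $C$. So a point of $\Gamma$ over $\nu$ has either $\zeta=0$ and $w=w'l$, or $\zeta=1$ and $w=w''l$. In both cases $w=\omega$. By Lemma \ref{descent}, $\omega$ is perfect on $Z_0$.

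The claim follows. Extend $\omega$ to a perfect function of degree one on $S$.

\medskip\noindent
\emph{Step 3: the two equations.} Let $\psi=(x,y,z,\omega):S\to k^4$. Since $\omega=v$ on $L$, only the vertex maps to the origin. By Lemma \ref{image}, $\psi(S)$ is an irreducible closed cone of dimension three. So $\psi(S)=V(f)$ for a form $f$.

The value of $v$ at a point of $S$ is determined by the image of the point under $\psi$:
\begin{itemize}
\item on $L$ we have $v=\omega$;
\item over $\PP^2\setminus\overline C$ we have $s\neq0$ and $v=\phi^Q/s$;
\item over $\overline C\setminus N$ we have $v=\omega-w$, and $w$ depends only on $(x,y,z)$;
\item over $\nu$, the values of $\omega$ and $l$ determine $\zeta^{qQ}$, hence $\zeta$, hence $v$ by (\ref{v}).
\end{itemize}
By Lemma \ref{image}, some power of $v$ equals $g\circ\psi$ for a form $g$. So the zero set of $f$ and $g$ in $k^4$ is $\psi(Z_0)$.

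By the definition of $\omega$, the sets $\psi(Z_0)$ and $\widehat C$ agree over $\overline C\setminus N$. Over $\nu$, the equation $v=0$ means $\zeta\in\{0,1\}$, and these two values give the lines over $P'$ and $P''$. Finally, $Z_0\cap L$ is the vertex. Hence $\psi(Z_0)=\widehat C$, and $C=V(f,g)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The \v{C}ech complex shows that (i) implies (ii).

Assume (ii). If $X$ were finite or empty, then $I$ would have height $h\geq n$, and $\HH^h_I(R)\neq0$. If $X$ were a disjoint union of nonempty closed sets $V(I_1)$ and $V(I_2)$, the Mayer--Vietoris sequence would give a surjection of $\HH^n_I(R)$ onto $\HH^{n+1}_\fm(R)\neq0$, because $\HH^{n+1}_{I_j}(R)=0$ for $j=1,2$. So (iii) holds.

We prove that (iii) implies (i) by induction on $n$. We may assume that $X\neq\PP^n$. If $n=2$, then $X$ is a plane curve.

Let $n=3$. Let $F$ be the product of the equations of the two-dimensional components of $X$, with $F=1$ if there are none. By Lemma \ref{connect}, $X=V(F)\cup C$ for a connected curve $C$. By Lemma \ref{space}, $C=V(f,g)$. Hence $X=V(Ff,Fg)$.

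Now let $n\geq4$. Following Kronecker, choose forms $h_1,\dots,h_{n-2}$ vanishing on $X$ so that $h_{j+1}$ vanishes on no component of $V(h_1,\dots,h_j)$ that is not contained in $X$. The closure $S_0$ of $V(h_1,\dots,h_{n-2})\setminus X$ has dimension at most two, so $K=S_0\cap X$ has dimension at most one. Let $C\supseteq K$ be a curve as in Lemma \ref{connect}.

The lines through two distinct points of $C$ sweep out a set of dimension at most $3<n$. Choose linear coordinates so that $(0:\dots:0:1)$ lies outside this set. Then $(x_0,\dots,x_{n-1})$ is injective on $\widehat C$. By Lemma \ref{image}, $x_n=h(x_0,\dots,x_{n-1})$ on $\widehat C$ for a perfect function $h$ of degree one. Apply the shear $x_n\mapsto x_n-h$ to $X$, $S_0$, $C$ and the hypersurfaces $V(h_j)$. We may thus assume that $C$ lies in the hyperplane $G=V(x_n)$.

By Lemma \ref{connect}, $X\cap G$ is connected, and it contains the curve $C$. By induction it is the zero set of $n-2$ forms in $G\cong\PP^{n-1}$. Since $S_0\cap X\subseteq G$, the open set $\PP^n\setminus S_0$ contains $X\setminus G$. On this open set, $V(h_1,\dots,h_{n-2})$ coincides with $X$. Lemma \ref{step}, with $r=n-2$, now shows that $X$ is the zero set of $n-1$ forms.
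\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
(a) We always have $\cd(I)\leq\ara(X)\leq n+1$. If $\cd(I)=n$, then $X\neq\emptyset$, and $\ara(X)\leq n$ by \cite{EE}. If $\cd(I)=n-1$, then $\ara(X)\leq n-1$ by Theorem \ref{main}.

(b) Since $\HH^1(X,\OO_X)\neq0$, the set $X$ has positive dimension, so $\ara(X)\leq n-1$. Take $I$ radical. By \cite[Theorem 1.1]{Ly06}, $\HH^{n+1-i}_I(R_\fm)=0$ if and only if Frobenius is nilpotent on $\HH^i_\fm(R/I)$. The degree zero part of $\HH^2_\fm(R/I)$ is $\HH^1(X,\OO_X)$. Hence $\HH^{n-1}_I(R)\neq0$, and $\ara(X)\geq n-1$.

(c) The hypothesis implies that $I$ has height $n-1$. By Theorem \ref{main}, $X$ is the zero set of $n-1$ forms, and after taking powers they lie in $I$. They generate an ideal of height $n-1$, so they form an $R$-regular sequence. By the theorem of Hellus recalled in the introduction, they form a regular sequence on $D(\HH^{n-1}_I(R_\fm))$.
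\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CN} R. C. Cowsik and M. V. Nori, \emph{Affine curves in characteristic $p$ are set theoretic complete intersections}, Invent. Math. \textbf{45} (1978), 111--114.

\bibitem{EE} D. Eisenbud and E. G. Evans, \emph{Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces}, Invent. Math. \textbf{19} (1973), 107--112.

\bibitem{Fer} D. Ferrand, \emph{Set theoretical complete intersections in characteristic $p>0$}, in: Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math. \textbf{732}, Springer, 1979, 82--89.

\bibitem{Ha68} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968), 403--450.

\bibitem{Ha77} R. Hartshorne, \emph{Algebraic Geometry}, Springer, 1977.

\bibitem{Ha79} R. Hartshorne, \emph{Complete intersections in characteristic $p>0$}, Amer. J. Math. \textbf{101} (1979), 380--383.

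\bibitem{HP} R. Hartshorne and C. Polini, \emph{Quasi-cyclic modules and coregular sequences}, arXiv:1907.05472.

\bibitem{Hel} M. Hellus, \emph{Local Cohomology and Matlis Duality}, Habilitationsschrift, Leipzig, 2006.

\bibitem{Kle} S. L. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. \textbf{84} (1966), 293--344.

\bibitem{Kol} J. Koll\'ar, \emph{Quotient spaces modulo algebraic groups}, Ann. of Math. \textbf{145} (1997), 33--79.

\bibitem{Ly89} G. Lyubeznik, \emph{A survey of problems and results on the number of defining equations}, in: Commutative Algebra (Berkeley, 1987), Math. Sci. Res. Inst. Publ. \textbf{15}, Springer, 1989, 375--390.

\bibitem{Ly92} G. Lyubeznik, \emph{The number of defining equations of affine algebraic sets}, Amer. J. Math. \textbf{114} (1992), 413--463.

\bibitem{Ly06} G. Lyubeznik, \emph{On the vanishing of local cohomology in characteristic $p>0$}, Compos. Math. \textbf{142} (2006), 207--221.

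\bibitem{LY} G. Lyubeznik and T. Y\i ld\i r\i m, \emph{On the Matlis duals of local cohomology modules}, Proc. Amer. Math. Soc. \textbf{146} (2018), 3715--3720.

\bibitem{Mah} T. Mahmut\c{c}epo\u{g}lu, \emph{On the Matlis duals of $\mathcal D$-modules in characteristic zero}, arXiv:2611.21166.

\bibitem{Moh} T. T. Moh, \emph{Set-theoretic complete intersections}, Proc. Amer. Math. Soc. \textbf{94} (1985), 217--220.

\bibitem{Mum} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem{SW} A. K. Singh and U. Walther, \emph{On the arithmetic rank of certain Segre products}, Contemp. Math. \textbf{390} (2005), 147--155.

\bibitem{St} U. Storch, \emph{Bemerkung zu einem Satz von M. Kneser}, Arch. Math. \textbf{23} (1972), 403--404.

\end{thebibliography}

\end{document}
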